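\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A variation norm theorem for eigenfunction expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed Riemannian manifold, the partial sums of the eigenfunction expansion of $f$ at integer radii have finite $r$-variation almost everywhere if $r>2$ and $\log^{1/2+\eps}(2+\sqrt{-\Delta})f\in L^2$. In particular the Rademacher-Menshov weight $\log^2$ can be replaced by $\log^{1+\eps}$ for spherical harmonic expansions in all dimensions. The proof combines the variation norm Carleson theorem with a non-concentration estimate for spectral clusters, which has only a logarithmic loss and is obtained by an entropy argument.
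\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $d\ge2$, and let $\phi_i$ be an orthonormal basis of eigenfunctions of $P=\sqrt{-\Delta}$, with eigenvalues $\lambda_i$. For $f\in L^2(M)$ we consider the partial sums
\[
S_\lambda f=\sum_{\lambda_i<\lambda}\langle f,\phi_i\rangle\phi_i .
\]
The Rademacher-Menshov theorem, which uses only orthogonality, shows that they converge almost everywhere if $\log(2+P)f\in L^2$; see \cite{meaney}. In classical language, $\log^2\lambda$ is a Weyl multiplier. On the circle, Kolmogorov, Seliverstov and Plessner lowered this weight to $\log\lambda$ (see \cite[Ch.~XIII]{zygmund}), and forty years later Carleson \cite{carleson} removed it. In higher dimensions the analogue of Carleson's theorem is open even for the flat torus; see \cite{lusin} for a recent account. For Fourier integrals the weight $\log^2$ appears in \cite{carberysoria}, and Carbery \cite{carbery} asks whether the exponent can be lowered to $1$.

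We show that every exponent larger than $1$ is admissible at integer radii, with no assumption on the geometry. The result holds for the variation norms
\[
\|a\|_{V^r(\Lambda)}=\sup\Big(\sum_l|a_{\lambda^{l}}-a_{\lambda^{l-1}}|^r\Big)^{1/r},
\]
where $\lambda^0<\lambda^1<\dots$ runs through the finite increasing sequences in $\Lambda\subset\R$.

\begin{theorem}\label{main}
Suppose $r>2$ and $\eps>0$. Then
\[
\big\|\,\|S_kf\|_{V^r(k\in\N)}\big\|_{L^2(M)}\le C_{M,r,\eps}\big\|\log^{1/2+\eps}(2+P)f\big\|_{L^2(M)}.
\]
\end{theorem}

On spheres and on the standard torus the restriction to integer radii loses nothing (see Appendix \ref{app}).

\begin{corollary}\label{cor}
Let $M$ be the round sphere $S^d$ or the torus $\R^d/2\pi\Z^d$. Suppose that for some $\eps>0$
\[
\sum_i|\langle f,\phi_i\rangle|^2\log^{1+\eps}(2+\lambda_i)<\infty.
\]
Then, for almost every $x$, the function $\lambda\mapsto S_\lambda f(x)$ has finite $r$-variation on $(0,\infty)$ for all $r>2$, and converges to $f(x)$.
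\end{corollary}

The proof given here does not reach $\eps=0$, and we do not claim that the exponent is sharp.

We use the theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.2]{osttw}, in the case $p=2$: for every $q>2$,
\begin{equation}\label{varcar}
\Big\|\,\Big\|\int_{-\infty}^\xi\widehat F(\eta)e^{2\pi i\eta t}\,d\eta\Big\|_{V^q(\xi\in\R)}\Big\|_{L^2(dt)}\le C_q\|F\|_{L^2(\R)}.
\end{equation}
Applied along geodesics, \eqref{varcar} controls partial sums at frequency $N$ whose radii are $Nw^{-2}$-separated and are chosen once for each cube of diameter $w/N$. To let the radii depend on the point we need to know that spectral clusters do not concentrate inside such cubes.

\begin{theorem}\label{nc}
For every $A$ there is a $B$ such that the following holds for large $n$. Let $N=2^n$ and $1\le w\le2^{-\sqrt n}N^{1/2}$. Suppose that $f$ has spectrum in a subinterval of $[N,2N]$ of length $Nw^{-2}$, and that $Y\subset M$ has relative measure at most $n^{-B}$ in every ball of radius $w/N$. Then
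\[
\int_Y|f|^2\le n^{-A}\|f\|_2^2.
\]
\end{theorem}

In Euclidean space, estimates of this type with a loss $w^\eps$ were derived by Carbery, Iliopoulou and Wang \cite{ciw} from the refined decoupling theorem of \cite{giow}. That loss is too large for our application. Decoupling with logarithmic loss is known for the parabola \cite{gmw}; see also \cite{lossless} for recent work on subcritical exponents.

Our proof of Theorem \ref{nc} uses neither decoupling nor Nikodym maximal estimates, which can fail on manifolds \cite{ms}. Its idea is as follows. If $|f|^2$ oscillates in some direction, then two beams are present whose frequencies differ in that direction. The energy they share is transported along both, so at all larger scales it is evenly spread in that direction. This can happen in at most $d$ independent directions. We measure spreading by the entropy produced under a heat flow. Heat flow was applied to tubes by Bennett, Carbery and Tao \cite{bct}. The principle that a measure transported in $d$ independent directions is spread out underlies \cite{dr} and \cite{bw}, and entropy along the heat flow is used for such measures in \cite{dgpr}.

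Section \ref{local} collects the microlocal tools, and Section \ref{cube} contains the application of \eqref{varcar}. Section \ref{entropy} gives four lemmas on entropy, from which Theorem \ref{nc} is deduced in Section \ref{noncon}. Theorem \ref{main} is proved in Section \ref{conclusion}.

\medskip

{\it Some notation.} Throughout, $n$ is large and
\[
N=2^n,\qquad h=N^{-1},\qquad \kappa=2^{-\sqrt n}.
\]
Thus $\kappa$ is smaller than any fixed negative power of $n$. Constants implied by $\lc$ do not depend on $n$ or on any scale parameter. We write $S_J=\one_J(P)$ and $k_s(x)=s^{-d}(1+|x|/s)^{-2d-3}$.

\section{The local operators}\label{local}

We shall often use the variational form of the Rademacher-Menshov inequality (see \cite{lewko}),
\begin{equation}\label{rm}
\|a\|_{V^2(\{0,\dots,2^s\})}\le\sqrt2\sum_{i=0}^s\Big(\sum_l|a_{(l+1)2^i}-a_{l2^i}|^2\Big)^{1/2}.
\end{equation}
It follows by splitting each interval into maximal dyadic intervals. For a bounded operator $T$ between $L^2$ spaces it gives
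\begin{equation}\label{rmT}
\big\|\,\|TS_kf\|_{V^2(\Z\cap[N,2N])}\big\|_2\lc n\|T\|\,\|f\|_2 .
\end{equation}

In a coordinate chart let $p(x,\xi)=\frac12|\xi|_g^2$ and $H=-\frac12h^2\Delta$. Let $\Op(a)=a(x,hD)$ be the standard quantization. A function on $M$ is multiplied by a fixed cutoff, equal to $1$ near the spatial support of $a$, before $\Op(a)$ is applied. For $h^{1/2}\le\delta\le1$ let $S_\delta$ be the class of symbols, with values in the bounded operators between two Hilbert spaces, such that $\|\partial^\alpha a\|\lc_\alpha\delta^{-|\alpha|}$. The semiclassical calculus \cite[Chs.~4 and 14]{zworski} gives, for $a,b\in S_\delta$ and in the $L^2$ operator norm,
\begin{align}
\Op(a)&=O(1),\label{cv}\\
\Op(a)\Op(b)&=\Op(ab)+O(h\delta^{-2}),\label{comp}\\
[H,\Op(a)]&=-ih\Op(\{p,a\})+O(h^2\delta^{-2}).\label{comm}
\end{align}
In \eqref{comm} the symbol is supported in a fixed compact set. Commutation with $\delta(x-x_0)/h$ preserves $\Op(S_\delta)$, so \eqref{cv} also holds with the weight $(1+\delta|x-x_0|/h)^{-d-1}$. If $a$ is scalar and each $a(x,\cdot)$ is a bump function adapted to a ball of radius $O(\delta)$, then the size of the kernel gives
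\begin{equation}\label{kernel}
|\Op(a)U|^2\lc|U|^2*k_{h/\delta}.
\end{equation}

On functions with spectrum in $[N,2N]$ the identity is, up to $O(h)$, a finite sum of operators $\Op(\chi)$ in various charts. Here $\chi$ is independent of $h$ and has as small a support as we like, away from $\xi=0$. Fix such a $\chi$. After relabeling the coordinates we have $\partial_{\xi_d}p>0$ near its support, so bicharacteristics can be parametrized by the {\it height} $x_d$. Let $(y,\eta)\in\R^{d-1}\times\R^d$ be the point at which the bicharacteristic through $(x,\xi)$ crosses a fixed nearby height. Let $\pi(x,\xi)$ be either $(y,\eta)$ or $(y,\eta/|\eta|)$. Choose $\beta\in C_c^\infty$ whose integer translates sum to $1$, and put
\[
\chi_\theta=\chi\cdot\beta(\delta^{-1}\pi-\theta),\qquad\theta\in\Z^{2d-1}.
\]
We call these symbols {\it cells} for the first choice of $\pi$ and {\it conic cells} for the second. For each nonzero $\chi_\theta$ fix a {\it central} bicharacteristic $(c_\theta(x_d),x_d,\zeta_\theta(x_d))$ through its support. Let $\widetilde\chi_\theta$ be a similar cutoff equal to $1$ on $\supp\chi_\theta$.

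The $\ell^2$-valued symbol $(\chi_\theta)_\theta$ belongs to $S_\delta$. Since $\{p,\pi\}=0$, so does its Poisson bracket with $p$. Hence $\Pi=(\Op(\chi_\theta))_\theta$ satisfies
\begin{equation}\label{invariant}
\Pi=O(1),\qquad[H,\Pi]=O(h).
\end{equation}

\section{The cube estimate}\label{cube}

For $0\le j\le n-2\sqrt n$ put $w_j=2^{j/2}$. Let $\mathcal Q_j$ be a partition of $M$ into sets, called cubes, each of which contains a ball of radius $hw_j/2$ and lies in a ball of radius $hw_j$. The Voronoi cells of a maximal separated set will do.

\begin{proposition}\label{cubeprop}
For each $Q\in\mathcal Q_j$ let $\Lambda(Q)$ be a set of at most $K$ points of $2^{n-j}\Z\cap[N,2N]$. Then for every $\eps>0$
\[
\sum_{Q\in\mathcal Q_j}\int_Q\|S_\lambda f\|_{V^2(\Lambda(Q))}^2\lc_\eps K^\eps\|f\|_2^2.
\]
\end{proposition}

The following lemma lets us replace $P$ by a vector field on each cell.

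\begin{lemma}\label{intertwine}
Let $A_1,A_2$ be self-adjoint, with $\|\Pi\|\le1$ and $\|A_1\Pi-\Pi A_2\|\le1$. If $\Lambda\subset\R$ is $1$-separated, then
\[
\sum_{\lambda\in\Lambda}\big\|\big(\one_{(-\infty,\lambda)}(A_1)\Pi-\Pi\one_{(-\infty,\lambda)}(A_2)\big)f\big\|^2\lc\|f\|^2.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the convolution of $\one_{(-\infty,0)}$ with a Schwartz function of integral $1$ and spectrum in $[-1,1]$. The sum $\sum_\lambda|\one_{(-\infty,\lambda)}(x)-\sigma(x-\lambda)|^2$ is bounded, so we may replace the sharp cutoffs by $\sigma(\cdot-\lambda)$. The vector to be estimated then equals
\[
\int_{-1}^1e^{-i\lambda s}\varphi(s)\big(e^{isA_1}\Pi-\Pi e^{isA_2}\big)f\,\frac{ds}s
\]
with $\varphi$ bounded. By Duhamel's formula the operator in parentheses has norm at most $|s|$. Now use Bessel's inequality for separated exponentials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cubeprop}]
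Apply \eqref{rm} on each cube, at the cost of a power of $\log(2K)$. It then suffices to bound
\begin{equation}\label{fixedJ}
\sum_Q\sum_{J\in\mathcal J(Q)}\int_Q|S_Jf|^2,
\end{equation}
where $\mathcal J(Q)$ consists of at most $K$ disjoint intervals $[\lambda,\lambda')$ with endpoints in $\Lambda(Q)$. By \eqref{rmT} we may ignore operators of norm $O(\kappa)$ applied to $S_Jf$.

Use conic cells with $\delta=1/w_j$, so that $h\delta^{-2}\le\kappa^2$. By \eqref{comp} we may replace $S_Jf$ by $\sum_\theta\Op(\widetilde\chi_\theta)\Op(\chi_\theta)S_Jf$. We apply the weighted form of \eqref{cv} to the row operator $(\Op(\widetilde\chi_\theta))_\theta$, with the weight centered in $Q$. These weights have a bounded sum over $Q$, so \eqref{fixedJ} is reduced to
\begin{equation}\label{supJ}
\int\sum_\theta\sup_{\mathcal J}\sum_{J\in\mathcal J}|\Op(\chi_\theta)S_Jf|^2\,dx.
\end{equation}
The supremum is over all families of at most $K$ disjoint intervals with endpoints in $2^{n-j}\Z\cap[N,2N]$.

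Let $X_\theta(x)$ be the vector $(c_\theta'(x_d),1)$, normalized to unit length in the metric $g(x)$. Extend it to a smooth vector field on $\R^d$ with bounded derivatives and last component bounded below. The operator $D_\theta=-ih(X_\theta+\frac12\dv X_\theta)$ is self-adjoint on $L^2(\R^d)$. The symbol $|\xi|_g^2-(X_\theta\cdot\xi)^2$ is a sum of squares of smooth functions which are $O(\delta)$ on $\supp\chi_\theta$. By the Leibniz rule the family $(2H-D_\theta^2)\Op(\chi_\theta)$ therefore has its symbol in $\delta^2S_\delta$. With \eqref{invariant} this gives
\[
\Big(\bigoplus_\theta D_\theta^2\Big)\Pi-\Pi\,h^2P^2=O(\delta^2).
\]
The numbers $(h\lambda/\delta)^2$ are $1$-separated for $\lambda$ in our grid. By Lemma \ref{intertwine} we may replace $\Op(\chi_\theta)S_\lambda f$ in \eqref{supJ} by $\one_{(-h\lambda,h\lambda)}(D_\theta)\Op(\chi_\theta)f$, with a total error $O(\|f\|_2^2)$.

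Pass to flow coordinates for $X_\theta$ and multiply by the square root of the Jacobian. The projections of $D_\theta$ become partial Fourier integrals along the flow lines. H\"older's inequality and \eqref{varcar} now bound \eqref{supJ} by
\[
C_qK^{1-2/q}\sum_\theta\|\Op(\chi_\theta)f\|_2^2+O(\|f\|_2^2)\lc_qK^{1-2/q}\|f\|_2^2.
\]
Take $q$ close to $2$.
\end{proof}

\section{Entropy and transport}\label{entropy}

In this section we work in $\R^d$ and fix $1\le w\le2^n$. For $1\le r\le w$ let
\[
\Phi_r(x)=(r^2+|x|^2)^{-d/2}(1+|x|^2/w^2)^{-1}.
\]
For $1\le r,s\le w$ we have
\begin{equation}\label{phi}
\|\Phi_r\|_1\lc n,\qquad\Phi_r(x+y)\lc\Big(1+\frac{|y|}r\Big)^{d+2}\Phi_r(x),\qquad\Phi_r*k_s\lc n\,\Phi_{\max(r,s)}.
\end{equation}
For the last bound when $s>r$, use $\Phi_r\lc\Phi_s+\Phi_r\one_{|x|\le s}$. Thus convolution with $\Phi_1$ turns any density into a weight of $A_1$ type, at a cost $O(n)$ in mass.

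A {\it frame} of size $E\ge1$ is a set of $d$ vectors of length $E$ such that $\Sigma=\sum vv^T\ge\mathrm{Id}$. Let $g_t$ be the Gaussian density with covariance $t\Sigma$, and write $\mu_t=\mu*g_t$. We write $X\lessapprox Y$ if $X\le(nE)^CY$ with $C=C(d)$. If $\rho\ge0$ and $R=\rho*\Phi_1$, then \eqref{phi} gives, for $1\le t\le w^2$ and $l\le2$,
\begin{equation}\label{regular}
t^{l/2}|\nabla^lR_t|\le t^{l/2}\rho*\Phi_1*|\nabla^lg_t|\lessapprox\rho*\Phi_{\sqrt t}\lessapprox R_t .
\end{equation}

Fix dyadic numbers $1\le r_0<r_1\le w$. For a compactly supported density $\mu\ge0$ and a frame vector $v$ define the integrated Fisher information
\[
\I_v(\mu)=\int_{r_0^2}^{r_1^2}\int|v\cdot\nabla\log\mu_t|^2\,\mu_t\,dx\,dt.
\]
It is homogeneous of degree one and subadditive in $\mu$. The first two lemmas are standard consequences of de Bruijn's identity.

\begin{lemma}\label{relative}
Suppose $\mu_{t}\le R_{t}$ at $t=r_0^2$. Then
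\[
\sum_v\int_{r_0^2}^{r_1^2}\int\Big|v\cdot\nabla\log\frac{\mu_t}{R_t}\Big|^2\mu_t\,dx\,dt\le2\|\mu\|_1\log\frac{\|R\|_1}{\|\mu\|_1}.
\]
This remains true if a further vector, of any length, is added to the sum and to the definition of $\Sigma$ from time $r_0^2$ on.
\end{lemma}

\begin{proof}
The derivative of $\int\mu_t\log(\mu_t/R_t)$ is $-\frac12$ times the sum of the inner integrals. This quantity starts at or below $0$. By Jensen's inequality it is never less than $\|\mu\|_1\log(\|\mu\|_1/\|R\|_1)$.
\end{proof}

\begin{lemma}\label{sparse}
Let $\mu$ be a probability density carried by a union of dyadic $r_0$-cubes which fills at most a fraction $\beta$ of each dyadic $r_1$-cube. Then
\[
\sum_v\I_v(\mu)\ge2\log(1/\beta)-C\log(2E).
\]
\end{lemma}

\begin{proof}
The left side is twice the increase of the differential entropy of $\mu_t$. Let $X$ have law $\mu$, and let $\mathcal H_i$ be the Shannon entropy of the $r_i$-cube containing $X$. Then $\mathcal H_0\le\mathcal H_1+\log(\beta r_1^d/r_0^d)$.

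At time $r_0^2$ the entropy is at most $\mathcal H_0+d\log(CEr_0)$, by conditioning on the $r_0$-cube. At time $r_1^2$ the entropy conditional on the $r_1$-cube is at least $d\log r_1$. The entropy of that cube, given the diffused point, is at most $d\log(CE)$. So the entropy at time $r_1^2$ is at least $\mathcal H_1+d\log r_1-d\log(CE)$.
\end{proof}

The next lemma is the main one. It is important that its constants do not depend on the lengths of $a_1,a_2$. In the application these vectors are very long and nearly parallel.

\begin{lemma}\label{transport}
Let $v=a_1-a_2$ be a frame vector and $1\le s\le w$. Let $\rho_1,\rho_2,q\ge0$ be integrable, and suppose that for $i=1,2$
\begin{gather*}
\mu*k_{r_0}\le\rho_i*\Phi_{r_0},\\
a_i\cdot\nabla\rho_i=\dv F_i+f_i,\qquad|F_i|+r_1|f_i|\le\eps(\rho_i+\rho_i*k_s+q).
\end{gather*}
If $\eps\le(nE)^{-C_1}$, with $C_1=C_1(d)$ large, then
\[
\I_v(\mu)\lc\|\mu\|_1\log\frac{(nE)^C\|\rho_1+\rho_2\|_1}{\|\mu\|_1}+(nE)^C\|q\|_1.
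\]
\end{lemma}

\begin{proof}
Normalize $\|\mu\|_1=1$ and call the logarithm $\mathcal L$. We may assume $\mathcal L\ge1$. Put $R_i=\rho_i*\Phi_1*g_t$ and $q'=q*\Phi_{\sqrt t}$, suppressing $t$ from the notation. At $t=r_0^2$, and hence at all later times, $\mu_t\lessapprox R_i$. By \eqref{phi} and \eqref{regular},
\begin{equation}\label{slow}
t^{1/2}|a_i\cdot\nabla R_i|+t|\nabla(a_i\cdot\nabla R_i)|\lessapprox\eps(R_i+q'),\qquad t^{1/2}|\nabla R_i|\lessapprox R_i.
\end{equation}

Let $Z$ have law $\mu_t$. Let $\widetilde Z=Z+\sigma\sqrt t\,a_1$, where $\sigma$ is an independent centered normal variable of variance $1-r_0^2/t$. A tilde on a function denotes convolution with the law of $\sigma\sqrt t\,a_1$. The bounds \eqref{slow} persist after this convolution. We apply Lemma \ref{relative} with the extra vector $a_1$ to both $R_1$ and $R_2$. Since $a_2=a_1-v$, subtraction gives
\begin{equation}\label{ratio}
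\int_{r_0^2}^{r_1^2}\EE\big|a_2\cdot\nabla\log(\widetilde R_2/\widetilde R_1)(\widetilde Z)\big|^2dt\lc\mathcal L.
\end{equation}

Let $q''(z)=\int e^{-|y|}q'(z+y\sqrt t\,a_1)\,dy$. Call the outcome good if
\[
q''(Z)\le R_1(Z)\quad\text{and}\quad\widetilde{q'}(\widetilde Z)\le\min_i\widetilde R_i(\widetilde Z).
\]
The laws of $Z$ and $\widetilde Z$ are $\lessapprox R_i$ and $\lessapprox\widetilde R_i$ respectively, so a bad outcome has probability $\lessapprox\|q\|_1$. In the identity
\begin{equation}\label{three}
v\cdot\nabla\log\widetilde R_1=a_1\cdot\nabla\log\widetilde R_1-a_2\cdot\nabla\log\widetilde R_2+a_2\cdot\nabla\log(\widetilde R_2/\widetilde R_1),
\end{equation}
the first two terms on the right are $\lessapprox\eps t^{-1/2}$ at a good $\widetilde Z$.

We now remove the tildes on the left. Let $\Theta=(R_1,\sqrt t\,v\cdot\nabla R_1)$. If $q''(z)\le R_1(z)$, then \eqref{slow} and Gronwall's inequality give
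\[
|\Theta(z+y\sqrt t\,a_1)-\Theta(z)|\lessapprox\eps e^{2|y|}R_1(z),\qquad y\in\R.
\]
By averaging, the same holds with $\widetilde\Theta(z+y\sqrt t\,a_1)$ as the first term. Hence for a good outcome
\begin{equation}\label{untilde}
\sqrt t\,\big|v\cdot\nabla\log\widetilde R_1(\widetilde Z)-v\cdot\nabla\log R_1(Z)\big|\lessapprox\eps e^{2|\sigma|}.
\end{equation}
Here we divide by the first components when they are comparable. Otherwise \eqref{untilde} follows from the last bound in \eqref{slow}.

We combine \eqref{ratio}, \eqref{three} and \eqref{untilde}, and use the last bound in \eqref{slow} for bad outcomes. Since $\int dt/t\lc n$,
\[
\int_{r_0^2}^{r_1^2}\EE|v\cdot\nabla\log R_1(Z)|^2dt\lc\mathcal L+(nE)^C(\eps^2+\|q\|_1).
\]
Finally Lemma \ref{relative}, now without the extra vector, allows us to replace $R_1$ by $\mu_t$.
\end{proof}

The last lemma will be used to straighten geodesics.

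\begin{lemma}\label{shear}
Let $E$ be at most a fixed power of $n$. Let $\Psi$ be a volume preserving $C^1$ diffeomorphism of $\R^d$ with $|D\Psi-\mathrm{Id}|\lc\kappa$. Then $\I_v(\mu)\le\I_v(\Psi_*\mu)+\|\mu\|_1$.
\end{lemma}

\begin{proof}
Let $\|\mu\|_1=1$, and let $X,G$ be independent with laws $\mu,g_t$. The variable $l(G)=t^{-1/2}v\cdot\Sigma^{-1}G$ is standard normal, and
\[
t\int|v\cdot\nabla\log\mu_t|^2\mu_t=\big\|\EE[\,l(G)\mid X+G\,]\big\|_2^2=\sup_\varphi\EE\big[2l(G)\varphi(X+G)-\varphi(X+G)^2\big].
\]
With an error $O(e^{-n})$ we may truncate $l$ at $\pm n$ and require $|\varphi|\le n$. Write $\Psi(X+G)=\Psi(X)+G'$. Then $|G'-G|\lc\kappa|G|$. For fixed $X$ the map $G\mapsto G'$ preserves volume, so the conditional law of $G'$ is at $L^1$ distance $\lessapprox\kappa$ from $g_t$. Thus the suprema for $\mu$ and $\Psi_*\mu$ differ by $\lessapprox\kappa$. Integrate against $dt/t$.
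\end{proof}

\section{The non-concentration estimate}\label{noncon}

We prove Theorem \ref{nc} by contradiction. Suppose that $\|f\|_2=1$ and $\int_Y|f|^2>n^{-A}$. In this section the exponent in $n^{O(1)}$ depends only on $d$ and $A$.

\medskip
\noindent{\it Localization.}
For one of the symbols $\chi$ of Section \ref{local} we have $\int_Y|\Op(\chi)f|^2\gtrsim n^{-A}$. Let $\chi'$ be a slightly wider cutoff equal to $1$ on $\supp\chi$. Let $m_0(\xi)$ be a fixed bump function with the same property. Take cutoffs $\psi$ adapted to boundedly overlapping balls of radius $\kappa$, with $\sum\psi^2=1$. There is a real $p_0$ with $\|(H-p_0)f\|_2\lc w^{-2}$, and we have $h/\kappa\le w^{-2}$. By \eqref{comp} and \eqref{comm}, the quantities
\begin{equation}\label{quasi}
\|u^\circ\|_2^2+w^4\|(H-p_0)u^\circ\|_2^2+\kappa^{-2}\|u^\circ-\Op(\chi')u^\circ\|_2^2+\kappa^{-2}\|u^\circ-m_0(hD)u^\circ\|_2^2
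\end{equation}
for $u^\circ=\psi\Op(\chi)f$ have a bounded sum over $\psi$. Choosing one $\psi$ and normalizing, we get a function $u^\circ$ for which \eqref{quasi} equals $1$ and $\int_Y|u^\circ|^2\gtrsim n^{-A}$. Put $u=m_0(hD)u^\circ$ and replace $Y$ by $Y\cap\supp\psi$.

Choose affine coordinates, preserving the horizontal hyperplanes, in which the ball is centered at the origin and $g(0)=\mathrm{Id}$. Then dilate by $1/h$, preserving $L^2$ norms. From now on $x$ is the dilated variable. Thus $u$ has spectrum in a fixed ball, $\|u\|_2\lc1$ and $\int_Y|u|^2\gtrsim n^{-A}$. The set $Y$ has density $O(n^{-B})$ in balls of radius $w$.

We use the cells built from $\chi'$. Let $W_\theta(x_d)=(c_\theta'(hx_d),1)$ for $|hx_d|\le C\kappa$, extended by constants outside this range. Suppose that $m_\gamma$ are bump functions adapted to boundedly overlapping balls of radius $O(\delta)$ with centers $\zeta_\gamma$, and let $u_\gamma=m_\gamma(D)u$. Write $\theta\sim(x,\gamma)$ if $|hx|\le C\kappa$ and $(hx,\zeta_\gamma)$ is within $C\delta$ of the central bicharacteristic of $\theta$. For fixed $x$, each $\theta$ is related to $O(1)$ indices $\gamma$, and conversely.

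\begin{lemma}\label{beams}
Let $w^{-1}\le\delta\le1$. There are $\rho_\theta\ge0$ with $\sum\|\rho_\theta\|_1\lc1$ such that
\begin{gather}
|u_\gamma(x)|^2\lc\sum_{\theta\sim(x,\gamma)}\rho_\theta*k_{1/\delta}(x)+q_\gamma(x),\label{dom}\\
W_\theta\cdot\nabla\rho_\theta=\dv F_\theta+f_\theta,\qquad|F_\theta|\lc\delta(\rho_\theta+\rho_\theta*k_{1/\delta}+q_\theta),\label{flow}
\end{gather}
where $\sum\|q_\gamma\|_1+\sum\|q_\theta\|_1\lc\kappa^2$ and $\sum\|f_\theta\|_1\lc w^{-2}$.
\end{lemma}

\begin{proof}
Multiply $\chi_\theta$ and $\widetilde\chi_\theta$ by nested spatial cutoffs to $|hx|\lc\kappa$ which equal $1$ on $\supp u^\circ$. The new symbols lie in $S_{\min(\delta,\kappa)}$, so the error in \eqref{comp} is $O(\kappa^2)$. Put $U_\theta=\Op(\chi_\theta)u^\circ$ and $b_\theta=\delta^{-1}(\xi-\zeta_\theta)\widetilde\chi_\theta$. With errors measured in $L^2(\ell^2)$, we obtain from \eqref{comp}, \eqref{comm} and \eqref{quasi}
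\begin{align*}
u_\gamma&=\sum_\theta\Op(m_\gamma m_0\widetilde\chi_\theta)U_\theta+O(\kappa),\\
\delta^{-1}(D-\zeta_\theta)U_\theta&=\Op(b_\theta)U_\theta+O(\kappa),\\
(H-p_0)U_\theta&=O(w^{-2}).
\end{align*}
The term indexed by $\theta$ in the first line vanishes at $x$ unless $\theta\sim(x,\gamma)$. By \eqref{kernel}, this gives \eqref{dom} for any $\rho_\theta$ comparable to $|U_\theta|^2$.

Let $\mathbf g=(\det g)^{1/2}g^{-1}$, evaluated at $hx$. The continuity equation reads
\[
\dv\big(\mathbf g\operatorname{Re}(\overline{U_\theta}\,DU_\theta)\big)=-2(\det g)^{1/2}\operatorname{Im}\big(\overline{U_\theta}\,(H-p_0)U_\theta\big)=:f_\theta.
\]
On $\supp U_\theta$ the vector $\mathbf g\zeta_\theta$ differs by $O(\delta)$ from its value on the central geodesic at the same height. That value is $s_\theta(x_d)W_\theta(x_d)$, with $s_\theta$ comparable to $1$. Put $\rho_\theta=s_\theta|U_\theta|^2$. The vector field under the divergence is then
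\[
W_\theta\rho_\theta+O\big(\delta|U_\theta|^2+\delta^{-1}|(D-\zeta_\theta)U_\theta|^2\big).
\]
Since $\dv W_\theta=0$, \eqref{flow} follows from \eqref{kernel}.
\end{proof}

\noindent{\it Parameters and scales.}
Let $C_1=C_1(d)$ be large, and at least as large as in Lemma \ref{transport}. Define
\[
E_0=1,\qquad\tau_m=(nE_m)^{-C_1},\qquad E_{m+1}=n^2E_m/\tau_m,\qquad\nu=\tau_d^3.
\]
These are fixed powers of $n$. We shall choose $B_1$ and $B_2$ large depending on $d$ and $A$, and then $B$ much larger.

Since $u$ is band limited, the unit cubes in which $Y$ has density less than $n^{-A-1}$ contribute $O(n^{-A-1})$ to $\int_Y|u|^2$. Let $Y'$ be the union of the other unit cubes. It has density $O(n^{A+1-B})$ in balls of radius $w$. It is nonempty, so $w\ge2n^{B_1}$ if $B$ is large.

For $x\in Y'$ and $0\le m\le d+1$ let $j_m(x)$ be the least $j\ge0$ such that $Y'$ has density at most $n^{-mB_2}$ in the dyadic $2^j$-cube containing $x$. By minimality that density is at least $2^{-d}n^{-mB_2}$. For large $B$ we have $2^{j_{d+1}}\le n^{-B_1}w$. By pigeonholing there is a set $Y_0\subset Y'$ on which all $j_m$ are constant and $\int_{Y_0}|u|^2\ge n^{-O(1)}$. It has the following property.
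\begin{equation}\label{windows}
\parbox{0.8\textwidth}{The dyadic $2^{j_m}$-cubes meeting $Y_0$ fill at most a fraction $2^dn^{-B_2}$ of any dyadic $2^{j_{m+1}}$-cube.}
\end{equation}

\noindent{\it The selection of directions.}
At stage $m\in\{0,\dots,d\}$ we have a set $Y_m\subset Y_0$ with $\int_{Y_m}|u|^2\ge n^{-O(1)}$. We also have unit vectors $b_0,\dots,b_{m-1}$, each $b_i$ being at distance at least $\tau_i/n$ from the span of its predecessors. Let $\mathcal E_m$ be an orthonormal basis of their orthogonal complement. The vectors $E_mb_i$ and $E_me$, $e\in\mathcal E_m$, form a frame. At stage $m$ the functional $\I_v$ refers to this frame and to $r_0=2^{j_m}$, $r_1=2^{j_{m+1}}$.

Fix $e\in\mathcal E_m$ and a dyadic $r\in[r_0,r_1)$, and put $\delta=\nu/r$. Write $u=\sum_{l\in\Z}u_l$ by a smooth, equally spaced partition of unity in the variable $\xi\cdot e$, with spacing $\tau_m/r$. Split each $u_l$ further into pieces $u_\gamma$ by a smooth partition at scale $\delta$, with centers $\zeta_\gamma\in\delta\Z^d$. Define
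\[
\Gamma_{e,r}=\sum|u_\gamma||u_{\gamma'}|,
\]
where the sum is over the pairs for which $\ell=\zeta_\gamma-\zeta_{\gamma'}$ satisfies
\begin{equation}\label{pairs}
|\ell\cdot e|\ge\tau_m/r,\qquad|\ell|\le n/r.
\end{equation}
Let $\Phi^e$ and $k^e_s$ be the one dimensional versions of $\Phi_1$ and $k_s$, regarded as measures on the line $\R e$. For $F\ge0$ write $F^*=F*\Phi^e*\Phi_r$. Such functions vary slowly at scale $r$, in the sense of \eqref{phi}. Moreover $(|u|^2)^*$ dominates the local average of $|u|^2$ at scale $r$, so
\begin{equation}\label{flatmeasure}
\int_{|y-x|\le r}\frac{|u|^2}{(|u|^2)^*}\,dy\lc r^d.
\end{equation}
Call $x$ {\it active} if $\Gamma_{e,r}^*(x)>\tau_m(|u|^2)^*(x)$ for some $e$ and $r$.

If the inactive points carry at least half of $\int_{Y_m}|u|^2$, we stop. This happens at stage $d$ at the latest, since $\mathcal E_d$ is empty.

Otherwise we pigeonhole in $e$, $r$ and $\ell$, for which there are $n^{O(1)}$ choices. Let $\Gamma_\ell$ be the part of $\Gamma_{e,r}$ with the chosen difference $\ell$. Then $\Gamma_\ell^*\ge n^{-O(1)}(|u|^2)^*$ on a subset of $Y_m$ of $|u|^2$-mass at least $n^{-O(1)}$. Put $b_m=\ell/|\ell|$. By \eqref{pairs}, $|b_m\cdot e|\ge\tau_m/n$, as required.

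Consider the pairs of cells $\alpha=(\theta_1,\theta_2)$ such that $\theta_1\sim(x,\gamma)$ and $\theta_2\sim(x,\gamma')$ for some $x$ and some $\gamma,\gamma'$ with $\zeta_\gamma-\zeta_{\gamma'}=\ell$. The two central bicharacteristics differ by $(0,\ell)+O(\delta)$ at one height. Since $\kappa|\ell|\le\delta$, they do so at every height of size $O(\kappa)$. In particular each cell lies in $O(1)$ pairs. Let
\[
\sigma_\alpha=\min_{i=1,2}\rho_{\theta_i}*k_{1/\delta}.
\]
By \eqref{dom} and the inequality $ab\le L\min(a^2,b^2)+L^{-1}(a^2+b^2)$,
\[
\Gamma_\ell\lc L\sum_\alpha\sigma_\alpha+q,\qquad\|q\|_1\lc L^{-1}+L\kappa^2.
\]
By \eqref{flatmeasure}, the set where $q^*\ge\lambda(|u|^2)^*$ has $|u|^2$-mass $O(\lambda^{-1}n^2\|q\|_1)$. Taking for $L$ a large power of $n$, we obtain $Y_{m+1}\subset Y_m$, of mass at least $n^{-O(1)}$, such that
\begin{equation}\label{shared}
(|u|^2)^*\le n^{O(1)}\sum_\alpha\sigma_\alpha^*\quad\text{on }Y_{m+1}.
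\end{equation}
We then pass to stage $m+1$.

\medskip

Let $m$ now be the stage at which we stop, and write $E=E_m$. Let $\mu$ be the restriction of $|u|^2$ to the inactive part of $Y_m$, normalized to mass $1$. Then $\mu\le n^{O(1)}|u|^2$. We claim that for every vector $v$ of the frame
\begin{equation}\label{claim}
\I_v(\mu)\le C(d,A)\log n.
\end{equation}
For large $B_2$ this contradicts \eqref{windows} and Lemma \ref{sparse}, and so proves Theorem \ref{nc}.

\begin{proof}[Proof of \eqref{claim} for $v=Ee$, $e\in\mathcal E_m$]
Let $R=|u|^2*\Phi^e*\Phi_1$. Then $\|R\|_1\lc n^2$, and $|u|^2\lc R$ because $u$ is band limited. Let $r^2\le t\le4r^2$. We expand $|u|^2$ and estimate $e\cdot\nabla R_t$ in three parts.

First consider the terms $u_l\overline{u_{l'}}$ with $|l-l'|\le10$. Remove the common modulation from the two factors before differentiating. Bessel's inequality for equally spaced bump functions then gives
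\[
\sum_{|l-l'|\le10}|e\cdot\nabla(u_l\overline{u_{l'}})|\lc\frac{\tau_m}r\,|u|^2*k^e_{r/\tau_m}.
\]
Since $\Phi^e*k^e_{r/\tau_m}\lc n\Phi^e$, these terms contribute $\lessapprox\tau_mr^{-1}(|u|^2)^*$.

The remaining terms are sums of products $u_\gamma\overline{u_{\gamma'}}$ that satisfy the first condition in \eqref{pairs}. If the second condition fails, then $\widehat{g_t}$ is $O(e^{-cn^2})$ near the spectrum of the product, and
\[
|(u_\gamma\overline{u_{\gamma'}})*\nabla g_t|\lc e^{-c'n^2}|u|^2*k_{1/\delta}.
\]
There are $e^{O(n)}$ such products, so they too contribute $\lessapprox\tau_mr^{-1}(|u|^2)^*$. The other products contribute $\lessapprox r^{-1}\Gamma_{e,r}^*$ by \eqref{regular}.

We also have $(|u|^2)^*\lessapprox R_t$. By slow variation, for inactive $x$ and all $y$,
\[
r\,|e\cdot\nabla\log R_t(x+y)|\lessapprox\tau_m(1+|y|/r)^{2d+4}.
\]
Hence $\int_{r_0^2}^{r_1^2}\int|v\cdot\nabla\log R_t|^2\mu_t\,dx\,dt\lessapprox\tau_m^2$. This integral is at most $1$ if $C_1$ is large. Now apply Lemma \ref{relative}.
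\end{proof}

\begin{proof}[Proof of \eqref{claim} for $v=Eb_{m'}$, $m'<m$]
Let $e,r,\delta,\ell,\sigma_\alpha$ and the operation $F\mapsto F^*$ be those chosen at stage $m'$. Note that $r\le r_0$. Split $\mu=\sum\mu_\alpha$, where $\mu_\alpha=\mu\sigma_\alpha^*/\sum_{\alpha'}\sigma_{\alpha'}^*$. By \eqref{shared},
\[
\mu_\alpha\le n^{O(1)}\sigma_\alpha^*\,|u|^2/(|u|^2)^*.
\]
Thus \eqref{flatmeasure} and \eqref{phi} give, for $i=1,2$,
\begin{equation}\label{both}
\mu_\alpha*k_{r_0}\le n^{O(1)}\sigma_\alpha^**k_{r_0}\le n^{O(1)}(\rho_{\theta_i}*\Phi^e)*\Phi_{r_0}.
\end{equation}

Write $W_i=W_{\theta_i}$. This field has Lipschitz constant $O(h)$, and $\Phi^e$ has first moment $O(w)$. So commuting $W_i$ with convolution by $\Phi^e$ costs $O(hw)=O(\kappa^2\delta)$ in $L^1$. Therefore $\rho_{\theta_i}*\Phi^e$ satisfies \eqref{flow}, with the total errors increased by a factor $O(n)$.

We straighten the first field by the shear
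\[
\Psi(x)=x-\int_0^{x_d}\big(W_1(s)-W_1(0)\big)\,ds,
\]
to which Lemma \ref{shear} applies. It sends $W_i$ to $W_i-W_1+W_1(0)$. The difference $W_2-W_1$ varies by $O(\kappa|\ell|)$, so the new field is $W_i(0)+O(\delta)$. Both \eqref{both} and the bound in \eqref{flow} are preserved by $\Psi$ up to constants.

Let $V_i=g^{-1}\zeta_{\theta_i}$ be the velocity of the central bicharacteristic at height $0$. It is a multiple of $W_i(0)$ by a factor comparable to $1$. Since $g(0)=\mathrm{Id}$,
\[
V_1-V_2=\ell+O(\delta).
\]
This is the place where the metric must be positive definite. Put $a_1=EV_1/|\ell|$ and $a_2=a_1-v$. Then $a_2=E(V_2+O(\delta))/|\ell|$.

The hypotheses of Lemma \ref{transport} now hold for $\Psi_*\mu_\alpha$ and $\rho_i=n^{O(1)}\Psi_*(\rho_{\theta_i}*\Phi^e)$, with
\[
\eps=CE\delta/|\ell|\le CE\nu/\tau_{m'}\le(nE)^{-C_1}.
\]
The error $q=q_\alpha$ collects the terms $q_{\theta_i}$, the commutators, and $r_1\delta^{-1}|f_{\theta_i}|$. Hence
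\[
\sum_\alpha\|q_\alpha\|_1\le n^{O(1)}(\kappa^2+r_1^2w^{-2})\le n^{O(1)-2B_1}.
\]
The masses of the $\rho_i$, summed over $\alpha$, are at most $n^{O(1)}$. We add the conclusions of Lemmas \ref{transport} and \ref{shear} over $\alpha$, using the subadditivity of $\I_v$ and the concavity of the logarithm. This gives
\[
\I_v(\mu)\le C(d,A)\log n+n^{O(1)-2B_1},
\]
which proves \eqref{claim} for large $B_1$.
\end{proof}

\section{Conclusion of the proof}\label{conclusion}

We first show that, for every $\eps>0$,
\begin{equation}\label{block}
\big\|\,\|S_kf\|_{V^r(\Z\cap[N,2N])}\big\|_2\lc_\eps n^{1/2+\eps}\|f\|_2.
\end{equation}
We may assume $r<\infty$. When a set of indices is cut into consecutive blocks, the $r$-variation is at most the $r$-variation along the cut points plus twice the $\ell^2$ sum of the $r$-variations in the blocks. Let $j_*=\lfloor n-2\sqrt n\rfloor$ and cut at the multiples of $2^{n-j_*}$. By \eqref{rm} the blocks contribute $O(\sqrt n\|f\|_2)$. It remains to treat the cut points.

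For $0\le j\le j_*$ let $\Omega_j$ be the set of dyadic subintervals of $[N,2N)$ of length $2^{n-j}$. For $x\in Q\in\mathcal Q_j$ and $\omega\in\Omega_j$ put
\[
m_\omega(x)=\frac1{|Q|}\int_Q|S_\omega f|^2,\qquad G_j(x)^2=\sum_{\omega\in\Omega_j}m_\omega(x).
\]
Then $\|G_j\|_2\le\|f\|_2$. Let $A=2r/(r-2)$ and take $B$ from Theorem \ref{nc}. Call $\omega$ {\it heavy} at $x$ if $m_\omega(x)>n^{-A-B-1}G_j(x)^2$, and {\it light} otherwise. Let $\Lambda(Q)$ consist of the endpoints of the intervals of $\Omega_j$ that are heavy on $Q$, and of the endpoints of their dyadic ancestors in $[N,2N)$. It has $O(n^{A+B+2})$ elements.

The set $Y_\omega=\{|S_\omega f|^2>n^{B+1}m_\omega\}$ has density at most $n^{-B-1}$ in each cube of $\mathcal Q_j$. So Theorem \ref{nc} applies to it, with $w=w_j$. If $\omega$ is light at $x\notin Y_\omega$, then $|S_\omega f(x)|\le n^{-A/2}G_j(x)$. Let $L_j(x)$ be the $\ell^r$ norm of $S_\omega f(x)$ over the light $\omega\in\Omega_j$. Then
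\[
L_j\le(n^{-A/2}G_j)^{1-2/r}\Big(\sum_{\omega\in\Omega_j}|S_\omega f|^2\Big)^{1/r}+\Big(\sum_{\omega\in\Omega_j}|S_\omega f|^2\one_{Y_\omega}\Big)^{1/2}.
\]
H\"older's inequality and Theorem \ref{nc} give $\|L_j\|_2\lc n^{-1}\|f\|_2$.

Fix $x$ and a family of disjoint intervals whose endpoints are cut points. The full interval $[N,2N)$ is harmless, so we exclude it. Split each interval into maximal dyadic intervals. Those that are left children form a chain of adjacent intervals of strictly decreasing length, contained in the parent of the longest one. The same is true of the right children.

In each chain that has a heavy member, merge the shortest heavy member $\omega$ with all the longer members. If $\omega\in\Omega_j$, the merged interval has both endpoints in $\Lambda(Q_j(x))$, where $Q_j(x)$ is the cube of $\mathcal Q_j$ containing $x$. The merged intervals are disjoint, and all remaining members are light. Consequently the $r$-variation along the cut points is at most a constant times
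\[
\Big(\sum_{j\le j_*}\|S_\lambda f(x)\|^2_{V^2(\Lambda(Q_j(x)))}\Big)^{1/2}+\sum_{j\le j_*}L_j(x).
\]
By Proposition \ref{cubeprop} the first term has $L^2$ norm $O(n^{1/2+\eps}\|f\|_2)$. The second has norm $O(\|f\|_2)$. This proves \eqref{block} for large $n$, and for the remaining $n$ it follows from \eqref{rmT}.

Finally cut $\N$ at the powers of two, and let $f_n=S_{[2^n,2^{n+1})}f$. By \eqref{block} the blocks contribute
\[
\lc\Big(\sum_n(1+n)^{1+2\eps}\|f_n\|_2^2\Big)^{1/2}.
\]
For the variation along the powers of two, apply \eqref{rm} in each range $2^s\le n+1<2^{s+1}$ and sum over $s$. This gives
\[
\sum_s(1+s)\Big(\sum_{2^s\le n+1<2^{s+1}}\|f_n\|_2^2\Big)^{1/2}\lc\Big(\sum_n(1+n)\|f_n\|_2^2\Big)^{1/2}.
\]
Theorem \ref{main} follows.

\appendix
\section{Spheres and tori}\label{app}

We prove Corollary \ref{cor}. On $S^d$ the distinct eigenvalues $\sqrt{k(k+d-1)}$ of $P$ differ by at least $1$. Every partial sum is therefore attained at an integer radius, and Theorem \ref{main} applies directly.

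On $\R^d/2\pi\Z^d$ let $f$ have spectrum in $[N,2N)$. Distinct eigenvalues in this range differ by at least $1/(4N)$. So each partial sum of $f$, evaluated at $4Nx$, is a partial sum of $f(4N\,\cdot)$ at an integer radius in $[4N^2,8N^2]$. Hence \eqref{block} holds on the torus with the variation taken over all real radii in $[N,2N]$. The blocks are summed as in Section \ref{conclusion}.

In both cases finite variation implies that $S_\lambda f(x)$ has a limit. Convergence in $L^2$ identifies the limit with $f(x)$ almost everywhere.

\end{document}
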